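\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{alemma}{Lemma}
\renewcommand{\thealemma}{A.\arabic{alemma}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Toroidal geons with small cross-section]{Toroidal geons with small cross-section for the Einstein--Maxwell equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth asymptotically flat solutions of the source-free Einstein--Maxwell equations in which a standing electromagnetic wave is held in a thin ring by its own gravity. Around the ring the metric is exactly static for a time that is exponentially long in the inverse thickness. These are the toroidal geons proposed by Wheeler in 1955. The construction rests on the elliptic system
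\[
\Ric(h)=2\,dU\otimes dU-2\,E\otimes E,\qquad \Delta_hU=|E|_h^2,\qquad \curl_h(e^UE)=\omega e^{-U}E
\]
for large $\omega$. As a consequence we obtain horizon-free data of unit mass whose electromagnetic energy stays for a time $T$ in a region of size $O(\ln\ln T)$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Light that interacts only with gravity obeys the source-free Einstein--Maxwell equations
\begin{equation}\label{EM}
\Ric(g)_{ab}=2\mathbf F_{ac}\mathbf F_b{}^c-\tfrac12 g_{ab}\mathbf F_{cd}\mathbf F^{cd},\qquad d\mathbf F=0,\qquad d{*\mathbf F}=0 .
\end{equation}
If the second fundamental form and the magnetic field vanish, an initial data set consists of a Riemannian metric $\gamma$ and a one-form $E$, the electric field, with
\begin{equation}\label{constraints}
\Scal(\gamma)=2|E|_\gamma^2,\qquad \dv_\gamma E=0 .
\end{equation}
Smooth data have a unique maximal globally hyperbolic development \cite{CG}.

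In 1955 Wheeler \cite{Wh} proposed that \eqref{EM} has regular solutions in which radiation is confined by its own gravity for a time much longer than its period of circulation. He called them \emph{geons}. His basic example was a standing wave bent into a ring, which loses energy only by tunnelling. His computations were done for an idealized spherical model with a time-averaged stress tensor. Ernst \cite{Er} studied linear and toroidal geons approximately. Brill and Hartle \cite{BH} and Anderson and Brill \cite{AB} developed the averaging method for gravitational waves. Whether such approximations describe long-lived solutions has been disputed, see Perry and Cooperstock \cite{PC}.

The closest rigorous result is due to Andr\'easson, Fajman and Thaller \cite{AFT}. They replace the Maxwell field by a gas of massless particles and construct static spherical shells. The survey of Ames and Andr\'easson \cite{AA} starts from Wheeler's toroidal geon and lists the axisymmetric massless case as open even for that kinetic model. High-frequency solutions of the vacuum equations that approximate null dust have been constructed \cite{HL,Tou}, but only on bounded time intervals and for small amplitude. In the negative direction, Tod \cite{Tod} and Chru\'sciel, Nguyen, Tod and Vasy \cite{CNTV} studied time-dependent Maxwell fields with a stationary metric. It is proved in \cite{CNTV} that these cannot be asymptotically flat. To our knowledge no geon of the equations \eqref{EM} themselves has been constructed.

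We construct toroidal geons here. The method comes from fluid mechanics. Cao and Wan \cite{CW} obtained thin helical vortex tubes by freezing the coefficients of an elliptic operator on the core and inserting a nondegenerate planar profile. They then removed the translation mode by a reduction in which only the leading logarithm of the self-interaction is needed. We follow this scheme, see Remark \ref{rem:CW}. Three difficulties are new. First, the gravitational field of the ring is not small. Second, parallel light rays do not attract each other \cite{TEP}, so the wave must travel in both directions, and interference then destroys axial symmetry. Third, the radiation tail cannot be removed and has to be solved for exactly.

Let $(\rho,\varphi,z)$ be cylindrical coordinates of $x\in\R^3$, and let $\mathcal C$ be the circle $\{\rho=1,\ z=0\}$. For a large integer $n$ define $\e\in(0,1)$, $\mu$ and $R$ by
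\begin{equation}\label{param}
4n^2\e^2=e\,|\ln\e|,\qquad \mu=\frac1{|\ln\e|},\qquad R=\exp\frac1{100\e}.
\end{equation}
Smoothness always refers to harmonic charts, which will be $C^3$-compatible with the coordinates $x$.

\begin{theorem}\label{thm1}
For every large $n$ there is a smooth asymptotically flat solution $(\gamma,E)$ of \eqref{constraints} on $\R^3$ such that $E$ has compact support and $\gamma$ has no closed embedded minimal surface. Its maximal development contains the region $\{|t|\le R,\ |x|\le R\}$, in which the metric is static,
\[
g=-e^{2U(x)}dt^2+\gamma,
\]
and the electric and magnetic fields are $E\cos\omega t$ and $-E\sin\omega t$. As $n\to\infty$:
\begin{enumerate}
\item $U$ is uniformly bounded and $\gamma$ is uniformly equivalent to the Euclidean metric. Outside any fixed neighbourhood of $\mathcal C$ the metric $g$ tends uniformly to the Minkowski metric. Moreover $U\to-1$ on $\mathcal C$ and $\omega/n\to e^{-2}$.
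\item The ADM mass is $M=(\pi+o(1))/|\ln\e|$.
\item The electromagnetic energy $\frac1{8\pi}\int e^U|E|_\gamma^2\,dv_\gamma$ equals $(\frac12+o(1))M$. For $0\le\Lambda\le\frac1{5\e}$, the fraction of it lying at distance more than $\Lambda\e$ from $\mathcal C$ is at most $Ce^{-\Lambda}$.
\end{enumerate}
\end{theorem}

\begin{remark}
No averaging and no matter model is involved: these are exact solutions of \eqref{EM}. By \cite{CNTV} one cannot take $R=\infty$. We make no claim about stability, or about times beyond $R$.
\end{remark}

Rescaling gives the following statement at fixed mass.

\begin{theorem}\label{thm2}
For every large $T$ there are smooth asymptotically flat data for \eqref{EM} on $\R^3$, with ADM mass $1$ and without closed embedded minimal surfaces, that have the following property. All but a fraction $o(1)$ of the electromagnetic energy lies in a tube of width $o(1)$ about a circle of coordinate radius $(\frac1\pi+o(1))\ln\ln T$. In that tube the metric and the energy density do not change during a proper time $T$.
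\end{theorem}

Section 2 reduces the problem to an elliptic system and states an existence theorem for it, Theorem \ref{thm3}. Section 3 introduces the limit problem and the approximate solutions. Theorem \ref{thm3} is proved in Sections 4 and 5, and Theorems \ref{thm1} and \ref{thm2} are deduced in Section 6. The linear estimates are collected in the Appendix.

\section{Static solutions and a generalized model}

Let $g=-e^{2U}dt^2+\gamma$, and put $h=e^{2U}\gamma$ and $H=e^{-4U}h$. Thus $H$ is the optical metric. As in \cite{Tod}, take the electric and magnetic fields to be $E\cos\omega t$ and $-E\sin\omega t$, with $\omega>0$. Maxwell's equations then say that $\curl_\gamma(e^UE)=\omega E$, that is,
\begin{equation}\label{beltrami}
\curl_Hv=\omega v,\qquad v=e^UE .
\end{equation}
The Poynting vector vanishes and the stress tensor does not depend on $t$. The Ricci tensor of $g$ has normal component $e^{2U}\Delta_hU$ and spatial part $\Ric(h)-2\,dU\otimes dU+(\Delta_hU)h$. Hence Einstein's equations become
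\begin{equation}\label{static}
\Ric(h)=2\,dU\otimes dU-2\,E\otimes E,\qquad \Delta_hU=|E|_h^2 .
\end{equation}
Write $\widehat T=T-\frac12(\tr_hT)h$. Equation \eqref{beltrami} gives $\dv_h(e^{-2U}v)=0$ and $\iota_vdv=0$, so
\begin{equation}\label{conserv}
\dv_h\widehat{E\otimes E}=|E|_h^2\,dU .
\end{equation}

We shall cut off $E$ at distance about $R$ and support the cut by an artificial stress $\Pi$. This leads to the system
\begin{equation}\label{model}
\begin{cases}
\Ric(h)=2\,dU\otimes dU-2\,E\otimes E+\Pi,\\
\Delta_hU=|E|_h^2-\frac14\tr_h\Pi,\\
\dv_\gamma E=0 .
\end{cases}
\end{equation}
Since $\Scal(\gamma)=e^{2U}(\Scal(h)+4\Delta_hU-2|dU|_h^2)$, the tensor $\Pi$ cancels in the scalar curvature. So \emph{every solution of \eqref{model} satisfies the constraints \eqref{constraints}}.

We fix some notation. Let $h_0$ be the Euclidean metric, $\partial$ the Euclidean derivative, $B_a=\{|x|<a\}$, and
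\[
\xi=(\rho-1,z),\qquad r=|\xi|,\qquad y=\xi/\e,\qquad s=\e+r .
\]
We write $D_a$ both for the solid torus $\{r<a\}$ and for its cross-section. Fix cutoffs $\chi,\chi_1$ depending only on $r$, with $\chi=1$ on $D_{1/4}$ and support in $D_{1/2}$, and $\chi_1=1$ on $D_{1/5}$ and support in $D_{1/4}$. Let $Nf=\frac1{2\pi}\ln|\cdot|*f$ on $\R^2$.

Let $\alpha=1/200$. For a weight $p>0$, let $\|f\|_{j,p}$ be the supremum over $x$ of $p(x)^{-1}$ times the $C^{j,\alpha}$ norm of $f$ on the ball of radius $s(x)/10$ about $x$, rescaled to unit size. For tensors we use Cartesian components. We write $f=O_j(p)$ if $\|f\|_{j,p}\le C$. Constants $C,c_0>0$ and terms $o(1)$ are uniform in $n$ and in the unknowns.

\begin{theorem}\label{thm3}
For every large $n$, system \eqref{model} has a smooth solution on $\R^3$ such that $E$ is supported in $B_{6R}$, $\Pi$ is supported in $B_{6R}\setminus B_{3R}$, and \eqref{beltrami} holds in $B_{3R}$. Moreover:
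\begin{enumerate}
\item $h$ is uniformly equivalent to $h_0$, $|U|\le C$, $(h,U)\to(h_0,0)$ at infinity, and $\partial h,\partial U=O_1(\mu^{0.98}s^{-1}\la x\ra^{-3/4})$;
\item $U\to-1$ on $\mathcal C$, $\omega/n\to e^{-2}$, and $|\Pi|\le CR^{-28}$;
\item $\int|E|_h^2\,dv_h=(4\pi^2+o(1))\mu$, and the integral over $\{r>\Lambda\e\}$ is at most $C\mu e^{-\Lambda}$ for $0\le\Lambda\le\frac1{5\e}$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:CW}
The following formal comparison guides the proof. The solutions of $-\e^2\dv(K\nabla u)=(u-q|\ln\e|)_+^p$ in \cite{CW} concentrate at extrema of $q^2\sqrt{\det K}$. Here $-U$ plays the role of $u/|\ln\e|$, and $K=\rho\,\mathrm{Id}$. A wave with angular number $n$ propagates where $-U>q(\rho):=\frac12\ln\frac n{\omega\rho}$. The function $q^2\rho$ has its nonzero critical value where $q=1$. This predicts $U\to-1$ on the ring and $\omega/n\to e^{-2}$.
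\end{remark}

Let $G$ be the group generated by the rotation $\mathsf r$ through $\pi/n$ about the $z$-axis and by $\mathsf i:(\varphi,z)\mapsto(-\varphi,-z)$. All metrics, source tensors and potentials below are $G$-invariant. A one-form $v$ is of \emph{type $n$} if $\mathsf i^*v=v$ and $\mathsf r^*v=-v$. A $G$-invariant tensor splits as $T=\bar T+\tilde T$, where $\bar T$ is its average over rotations about the $z$-axis. We call it \emph{oscillatory} if $\bar T=0$. For axisymmetric $T$, let $T^{\rm odd}$ be its odd part under $\varphi\mapsto-\varphi$. Numerical indices on such tensors refer to the frame $(\partial_\rho,\partial_z,\rho^{-1}\partial_\varphi)$, and $i,j,l\in\{1,2\}$ when used with this frame. For axisymmetric $F$, and for axisymmetric $f$ vanishing at infinity, put
\[
\|F\|_*=\|F\|_{0,\,s^{-2}\la x\ra^{-3/4}}+\sup_{a\le1/2}\Big|\int_{D_a}F\,d\xi\Big|,\qquad
\|f\|_{**}=\|\partial f\|_{1,\,s^{-1}\la x\ra^{-3/4}} ,
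\]
where frame components are integrated. Then $|f|\le C\|f\|_{**}\la x\ra^{-3/4}\ln(2+1/s)$.

\section{Approximate solutions}

The cross-section of the ring is modelled on the logarithmic Choquard equation. We use the following known facts \cite{CSV,CiW,BCV}. The equation $-\Delta\phi+\phi+(N\phi^2)\phi=0$ in $\R^2$ has a positive, radial, strictly decreasing solution $\phi$, which decays faster than any exponential. The kernel of its linearization
\[
Lf=-\Delta f+f+(N\phi^2)f+2\phi N(\phi f)
\]
in $L^2(\ln(2+|y|)dy)$ is spanned by $\partial_1\phi$ and $\partial_2\phi$.

Choose $t$ so that $a_0(y)=t^2\phi(ty)$ has $\int a_0^2=2\pi$, and put $\sigma_0=a_0^2$. Then $a_0$ is the ground state of $-\Delta+N\sigma_0$. Let $\mathcal Y$ be the space of functions on $\R^2$ that are even in $y_2$, with norm $\|\la y\ra^2\sigma\|_{L^2}$, and let $\mathcal Y_0$ be its subspace of mean zero. The operator $N$ maps $\mathcal Y_0$ compactly into the bounded continuous functions.

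For $\sigma\in\sigma_0+\mathcal Y_0$ and $\beta$ near $1$, the operator $-\Delta+\beta N\sigma$ has potential $\beta\ln\la y\ra+O(1)$. Let $a[\beta,\sigma]>0$ be its ground state, with $\int a^2=2\pi$. The ground state is simple and decays faster than any exponential, so $(\beta,\sigma)\mapsto a^2\in\mathcal Y$ is smooth. Its derivative in $\sigma$ at $(1,\sigma_0)$ is
\[
\mathcal K\varsigma=-2a_0\,\mathcal R(a_0N\varsigma),
\]
where $\mathcal R$ is the reduced resolvent at the lowest eigenvalue. The operator $\mathcal K$ is compact on $\mathcal Y_0$, and $|\mathcal K\varsigma|+|\nabla\mathcal K\varsigma|\le Ce^{-|y|}\|\varsigma\|_{\mathcal Y}$. Fix $\Xi(y)=y_1\Xi_0(y)$, where $\Xi_0\in C_c^\infty$ is radial, nonnegative and not zero. Then
\begin{equation}\label{Xi}
\int\Xi\,\partial_1N\sigma_0>0,\qquad \int\Xi\,\partial_1\sigma_0<0 .
\end{equation}

\begin{proposition}[Non-degeneracy]\label{nondeg}
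The operator $\mathcal A\varsigma=\varsigma-\mathcal K\varsigma+\Xi\int\Xi\varsigma$ is invertible on $\mathcal Y_0$.
\end{proposition}

\begin{proof}
Suppose first that $\varsigma=\mathcal K\varsigma$. After undoing the dilation, $f=\varsigma/(2a_0)$ satisfies $Lf\in\R\phi$ and $\int\phi f=0$. Differentiating the family $t^2\phi(ty)$ gives $Lf_0=\theta\phi$ for $f_0=2\phi+y\cdot\nabla\phi$. Here $\theta\neq0$, because $f_0$ is radial and nonzero. Also $\int\phi f_0=\int\phi^2\ne0$. Hence $f\in\ker L$, and by parity $\ker(I-\mathcal K)=\R\,\partial_1\sigma_0$.

The form $\int(\mathcal K\varsigma)N\varsigma'$ is symmetric, so the range of $I-\mathcal K$ is orthogonal to $\partial_1N\sigma_0$. If $\mathcal A\varsigma=0$, the first inequality in \eqref{Xi} gives $\int\Xi\varsigma=0$, and the second then gives $\varsigma=0$. The Fredholm alternative finishes the proof.
\end{proof}

Fix a small $\delta>0$, depending only on this limit problem. The unknowns are a number $q$, a function $\sigma\in\sigma_0+\mathcal Y_0$, an axisymmetric function $U'$, an oscillatory pair $(\tilde h,\tilde U)$, and an axisymmetric tensor
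\begin{equation}\label{u}
u=2k\,|d\xi|^2+2b\,\rho^2d\varphi^2+2\rho^2A^0\,d\varphi,\qquad A^0=A^0_id\xi^i .
\end{equation}
The \emph{admissible set} $\mathcal M$ is defined by
\begin{equation}\label{M}
\begin{gathered}
|q-1|\le\delta^2,\qquad\|\sigma-\sigma_0\|_{\mathcal Y}\le\delta,\qquad\|\sigma(\xi/\e)\|_{0,(\e/s)^4}\le\mu^{-0.02},\\
\|U'\|_{**}\le\mu^{1.5},\qquad\|u\|_{**}\le\mu^{0.98},\qquad\|u^{\rm odd}\|_{**}\le\mu^{1.45},\qquad\|b\|_{**}\le\mu^{1.8},\\
|k|\le3,\qquad\big|k|_{\mathcal C}+\tfrac12\big|\le\delta^2,\qquad\|(\tilde h,\tilde U)\|_{2,(\e/s)^{3/4}}\le\mu^{0.98}.
\end{gathered}
\end{equation}
The H\"older norm of $\sigma$ is taken over $\xi\in\R^2$. The set $\mathcal M$ is convex. It is compact for convergence of $\sigma$ in $\mathcal Y$ and of the fields in $C^2_{\rm loc}$. It contains the point with $q=1$, $\sigma=\sigma_0$, $k=\frac\mu4\chi\ln(\e^2+r^2)$ and all other fields zero.

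To a point of $\mathcal M$ we attach
\[
m=q\mu,\qquad\beta=qe^{1+2k|_{\mathcal C}},\qquad a=a[\beta,\sigma],\qquad W=\rho e^b .
\]
Let $dA^0=\tau^0\,d\rho\wedge dz$, and set
\[
A=A^0+f_\rho\,dz-f_z\,d\rho,\qquad f=N\big(\chi(e^{2k-3b}-1)\tau^0\big).
\]
In $D_{1/4}$ we then have $dA=\tau\,d\rho\wedge dz$ with $\tau=e^{2k-3b}\tau^0$. Define $h=\bar h+\tilde h$ and $U=\bar U+\tilde U$ by
\begin{equation}\label{ansatz}
\begin{aligned}
\bar h&=\chi\big(e^{2k}|d\xi|^2+W^2(d\varphi+A)^2\big)+(1-\chi)(h_0+u),\\
\bar U&=\Delta_{h_0}^{-1}\big(m\e^{-2}\chi\,\sigma(y)\big)+U' .
\end{aligned}
\end{equation}

\begin{lemma}\label{basic}
The metric $\bar h$ is uniformly equivalent to $h_0$, $|\bar U|\le C$, and
\begin{gather}
\partial\bar h,\ \partial\bar U=O_1(\mu^{0.98}s^{-1}\la x\ra^{-3/4}),\qquad\partial A=O_1(\mu^{1.45}s^{-1})\ \text{in }D_{1/2},\label{b1}\\
|\tilde h|+|\tilde U|\le C\mu^{1.98},\qquad|\partial\tilde h|+|\partial\tilde U|\le C\mu^{1.48}s^{-1}.\label{b2}
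\end{gather}
In $D_{1/4}$ we have
\begin{gather}
\bar U=m\,(N\sigma)(y)-q+U'',\qquad U''=o(1),\qquad|\partial U''|\le C(\mu^{0.98}s^{-1/2}+\mu^{1.5}s^{-1}),\label{b3}\\
\|\nabla_\xi\bar U-m\xi/s^2\|_{L^2(D_{1/4})}\le C\mu^{0.98}.\label{b4}
\end{gather}
\end{lemma}

\begin{proof}
We have $|e^{2k-3b}-1|\le C\min\{1,\mu^{0.98}\ln(2/s)\}$. So the derivative of $\chi(e^{2k-3b}-1)\tau^0$ has $*$-norm at most $C\mu^{1.45}$, and Lemma \ref{A1} bounds $\partial A$. Outside $D_{1/8}$ we get $A-A^0=O_2(\mu^{2.4})$ directly. Lemma \ref{A1} also gives \eqref{b3} and the rest of \eqref{b1}. Estimate \eqref{b2} follows from \eqref{poincare}. Finally $\nabla N\sigma=y/(1+|y|)^2+O(\mu^{-0.02}\la y\ra^{-2})$, which gives \eqref{b4}.
\end{proof}

Let $\mathsf D_i=\partial_i-A_i\partial_\varphi$. For an axisymmetric symmetric tensor $T$ put $\mathcal JT=\chi T'+(1-\chi)T$, where
\[
T'_{ij}=T(\mathsf D_i,\mathsf D_j),\qquad T'_{3i}=e^b\rho^{-1}T(\partial_\varphi,\mathsf D_i),\qquad T'_{33}=e^{2k}W^{-2}T(\partial_\varphi,\partial_\varphi).
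\]
The map $\mathcal J$ and its inverse have coefficients $O_0(1)$. In $D_{1/4}$ the Kaluza--Klein formulas give
\begin{equation}\label{KK}
\begin{aligned}
(\mathcal J\Ric\bar h)_{ij}&=-\Delta_\xi k\,\delta_{ij}-W^{-1}(W_{ij}-k_iW_j-k_jW_i+k_lW_l\delta_{ij})-\tfrac12W^2e^{-2k}\tau^2\delta_{ij},\\
(\mathcal J\Ric\bar h)_{33}&=-W^{-1}\Delta_\xi W+\tfrac12W^2e^{-2k}\tau^2,\\
(\mathcal J\Ric\bar h)_{3i}&=\tfrac12\rho^{-2}\epsilon_{ij}\,\partial_j(W^3e^{-2k}\tau)=\tfrac12\rho^{-2}\epsilon_{ij}\,\partial_j(\rho^3\tau^0).
\end{aligned}
\end{equation}
Let $\Ric'$ be the linearized Ricci operator at $h_0$, and put $\mathcal Q=\mathcal J\Ric(\bar h)-\Ric'(u)$. In $D_{1/4}$, the components $\mathcal Q_{ij}$ contain only products $\partial k\,\partial b$, $\partial b\,\partial b$ and $\tau^2$, and $\mathcal Q_{33}$ contains only the last two. Outside $D_{1/4}$ the tensor $\mathcal Q$ is quadratically small. Thus
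\begin{equation}\label{Q}
\begin{gathered}
\mathcal Q_{ij}=O_0(\mu^{2.78}s^{-2}),\qquad\mathcal Q_{33}=O_0(\mu^{2.9}s^{-2}),\qquad\mathcal Q_{3i}=0\quad\text{in }D_{1/4},\\
\mathcal Q=O_0(\mu^{1.96}s^{-11/4})\quad\text{outside }D_{1/4}.
\end{gathered}
\end{equation}

\section{The reduction}

Fix a point of $\mathcal M$. We first solve \eqref{beltrami} exactly for the given metric. We then solve \eqref{model} up to gauge terms and one multiplier.

\subsection{The trapped wave}
Let $\mathbb T$ be the three-torus with coordinates $\xi\in[-1,1]^2$ and $\varphi$, carrying the metric
\[
H^\sharp=\chi H+(1-\chi)(|d\xi|^2+d\varphi^2).
\]
Near $\mathcal C$ put $\varphi'=\varphi+A_i|_{\mathcal C}\,\xi^i$ and $\Theta=\cos(n\varphi')\,d\rho+\sin(n\varphi')\,dz$. This form is of type $n$.

\begin{lemma}\label{trapped}
The smallest positive eigenvalue $\omega_0$ of $\curl_{H^\sharp}$ on forms of type $n$ is simple, has distance at least $1$ from the rest of the spectrum, and equals $(e^{-2q}+o(1))n$. Let $v_0$ be its eigenform with $\|v_0\|_{L^2}=\e$. Then:
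\begin{enumerate}
\item $e^{|y|}(\int|v_0|^2d\varphi)^{1/2}$ is bounded in $H^1$ as a function of $y$;
\item $v_0=t\,a(y)\Theta+o(1)$ in $L^2(D_{1/4};dy\,d\varphi)$, for a number $t$ with $c_0\le|t|\le C$;
\item $|v_0|+n^{-1}|\nabla v_0|\le C\mu^{-1/400}e^{-|y|}$;
\item the function $f=v_0(\partial_\varphi)$ satisfies $|f|+n^{-1}|\nabla f|\le C\mu^{0.485}e^{-|y|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. The potential.} Let $H_1$ be defined like $H^\sharp$, with $(\bar h,\bar U)$ in place of $(h,U)$. By \eqref{b2}, $H^\sharp=H_1+O(\mu^{1.98})$. Let $\mathsf W$ be the $H_1$-length of $\partial_\varphi$, and let $\mathsf D$ denote the derivative in the directions $H_1$-orthogonal to $\partial_\varphi$. In $D_{1/4}$ we have $\mathsf W=We^{-2\bar U}$. Put
\[
\kappa=n/\mathsf W|_{\mathcal C},\qquad\ell=\e\,e^{k-2\bar U}|_{\mathcal C},\qquad\mathcal V=\ell^2(n^2\mathsf W^{-2}-\kappa^2).
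\]
By \eqref{param} and \eqref{b3}, $\mathsf W|_{\mathcal C}=e^{2q}+o(1)\ge7$ and $4m\kappa^2\ell^2=\beta+o(1)$. In $D_{1/4}$ we have $\mathcal V=\kappa^2\ell^2(e^\Phi-1)$, where
\[
\Phi=4m\big(N\sigma(y)-N\sigma(0)\big)-2\ln\rho+o(\mu)\ln(2+|y|).
\]
The term $2\ln\rho$ is $o(\mu)$ if $r\le\e^{1/2}$. Otherwise it is at most $\frac12\le\frac43m\ln|y|$. Outside $D_{1/4}$ we have $\mathsf W\le2$. Therefore
\begin{equation}\label{V}
\mathcal V\ge\tfrac12\ln\la y\ra-C\ \text{ on }\mathbb T,\qquad\mathcal V=\beta\big(N\sigma-N\sigma(0)\big)+o(1)\ \text{ for bounded }y .
\end{equation}
Let $\lambda_1$ be the lowest eigenvalue of $-\Delta+\beta(N\sigma-N\sigma(0))$.

If $f\circ\mathsf r=-f$, the Fourier modes of $f$ in $\varphi$ are odd multiples of $n$. Let $f''$ collect the modes other than $\pm n$. Since $\kappa^2\ell^2\mu^{1.98}\to0$,
\begin{equation}\label{scalar}
\ell^2\!\int(|df|^2-\kappa^2f^2)\ge(1-o(1))\int\big(\ell^2|\mathsf Df|^2+\mathcal Vf^2+c_0\mu^{-1}f''^2\big)-o(1)\|f\|^2 .
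\end{equation}
Here the left side is computed with $H^\sharp$ and the right side with $H_1$.

\emph{Step 2. An upper bound.} The curl is self-adjoint, with discrete spectrum away from $0$. Hence $\omega_0\le\|dw\|^2/\int w\wedge dw$ whenever the denominator is positive. Take $w=\psi(y)\Theta$, with $\psi\in C_c^\infty$ fixed and even in $y_2$. For the frozen metric $\ell^2|dy|^2+\mathsf W|_{\mathcal C}^2\,d\varphi'^2$ we have $\curl w=\kappa w+d\psi\times\Theta$, and the two terms are orthogonal. So for that metric the quotient is
\[
\kappa\Big(1+\frac{\int|\nabla\psi|^2}{2\kappa^2\ell^2\int\psi^2}\Big).
\]
The denominator of the quotient does not depend on the metric. On the support of $w$, the terms $A-A|_{\mathcal C}$, $\tilde h$ and $\tilde U$ change $\|dw\|^2$ by a factor $1+o(\mu)$. On passing from the frozen metric to $H_1$, the density of $|\kappa w|^2$ is multiplied by $\mathsf W|_{\mathcal C}/\mathsf W=1+\mathcal V/(2\kappa^2\ell^2)+o(\mu)$, and that of $|d\psi\times\Theta|^2$ by $1+o(1)$. Letting $\psi$ approach $a$, we obtain $\ell^2(\omega_0^2-\kappa^2)\le\lambda_1+o(1)$.

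\emph{Step 3. Decay.} Let $v$ be an eigenform of type $n$ with eigenvalue $\omega\in[\omega_0,\omega_0+1]$ and $\|v\|=\e$. Since $\kappa\ell^2\to0$, the number $\lambda=\ell^2(\omega^2-\kappa^2)$ is at most $\lambda_1+o(1)$. Take the orthonormal frame $e_3,e_1,e_2$ obtained from $\partial_\varphi,\partial_\rho,\partial_z$ by the Gram--Schmidt process. Its connection coefficients satisfy $\e|\Gamma|+\e^2|\partial\Gamma|\le C\mu^{0.98}$. For a Lipschitz function $\psi(\xi)$,
\[
\|\curl(\psi v)\|^2+\|\dv(\psi v)\|^2=\int(\omega^2\psi^2+|d\psi|^2)|v|^2 .
\]
Take $\psi=1$ or $\psi=e^{|y|}$, and apply Bochner's formula. Since $\ell^2n|\Gamma|\le C\mu^{0.48}$, the components of $v$ satisfy
\begin{equation}\label{agmon}
\sum_{j=1}^3\ell^2\!\int\big(|d(\psi v_j)|^2-\kappa^2\psi^2v_j^2\big)\le\int\big((\lambda+o(1))\psi^2+\ell^2|d\psi|^2\big)|v|^2 .
\end{equation}
With \eqref{V} and \eqref{scalar}, the choice $\psi=1$ gives $\lambda\ge-C$, so $\omega=\kappa(1+O(\mu))$. From now on let $\psi=e^{|y|}$. As $\mathcal V$ dominates the right side of \eqref{agmon} outside a fixed disc in $y$, we get
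\begin{equation}\label{decay}
\|\psi v\|+\e\|\psi\,\mathsf Dv_j\|+\mu^{-1/2}\|\psi v_j''\|\le C\|v\| .
\end{equation}
This proves (1), because $\int v_j\partial_\varphi v_j\,d\varphi=0$.

\emph{Step 4. The limit.} Consider any sequence $n\to\infty$ of such eigenforms, for arbitrary points of $\mathcal M$. Along a subsequence $\beta$ converges and $\sigma$ converges weakly, so the limit potentials and their ground states converge. Write $v_j-v_j''=\operatorname{Re}(P_j(y)e^{in\varphi'})$. Since $n\e|A-A|_{\mathcal C}|\to0$ for bounded $y$, \eqref{decay} shows that $P$ is bounded in $H^1_{\rm loc}$ and, along a further subsequence, converges in $L^2$ to a nonzero limit. By \eqref{scalar} and \eqref{agmon} with weight $1$, the Rayleigh quotient of the limit is at most $\lambda_1$. So the limit is the ground state times a constant vector.

Dividing $\curl v=\omega v$ by $\kappa$ gives $ie_3\times P=P$ in the limit. Hence the constant vector is a complex multiple of the polarization of $\Theta$. Invariance under $\mathsf i$ makes the multiple real. This proves (2). Two orthogonal eigenforms cannot both have such a limit. Hence $\omega_0$ is simple and is the only eigenvalue in $[\omega_0,\omega_0+1]$.

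\emph{Step 5. Pointwise bounds.} By (1) and $H^1(\R^2)\subset L^{400}$, the quadratic mean of $\psi v$ over a ball of radius $C/n$ is at most $C\mu^{-1/400}$. Here we use that such a ball contains a full period in $\varphi$ and has radius $C\mu^{1/2}$ in $y$. Interior elliptic estimates at scale $1/n$ give (3).

Next, $\omega v_3=e_1v_2-e_2v_1+O(|\Gamma||v|)$, so $\|\psi v_3\|\le C\mu^{1/2}\|v\|$. The Weitzenb\"ock formula gives
\[
|(\Delta+\omega^2)v_3|\le C\mu^{0.98}(\e^{-1}|\nabla v|+\e^{-2}|v|).
\]
Testing with $\psi^2v_3$ and using \eqref{scalar}, we obtain $\e\|\mathsf D(\psi v_3)\|\le C\mu^{0.49}\|v\|$. The argument for (3), applied to this scalar equation, now gives (4).
\end{proof}

\subsection{The radiation tail}
Put $v_1=\chi_1v_0/\e$ and $P=\curl_H-\omega_0$ on $\R^3$. By \eqref{decay}, $\|Pv_1\|_{L^2}\le Ce^{-1/(5\e)}=CR^{-20}$.

\begin{lemma}\label{apriori}
Every smooth form $w$ of type $n$ with compact support in $B_{8R}$ satisfies
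\[
\|w\|\le CR\big(\|Pw\|+|\la w,v_1\ra|\big).
\]
\end{lemma}

\begin{proof}
On a ball containing the support, write $w=w'+d\phi$, where $\phi$ vanishes on the boundary and $\dv w'=0$. Then $w'$ is normal to the boundary, and $\|Pw\|^2=\|Pw'\|^2+\omega_0^2\|d\phi\|^2$.

First let $w$ be supported in $D_{1/2}\setminus D_{1/10}$, where $H=h_0+o(1)$. For the metric $h_0$ on $B_2$, Gaffney's inequality and the symmetry give $\|\curl w'\|\ge\|\partial w'\|\ge\frac{n-1}2\|w'\|$. Since $n/8\le\omega_0\le n/6$, we get $\|Pw\|\ge c_0n\|w\|$. Replacing $h_0$ by $H$ changes $d-\omega_0*$ by $o(n)$, so the bound persists.

Now let $w$ be general and put $S=D_{1/4}\setminus D_{1/5}$. Apply the last bound to $\chi_2e^{-c_1n\operat{dist}(x,S)}w$, where $c_1>0$ is small and $\chi_2$ is an axisymmetric cutoff supported in $D_{1/2}\setminus D_{1/10}$ and equal to $1$ near $\overline S$. This gives
\begin{equation}\label{barrier}
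n\|w\|_{L^2(S)}\le C\|Pw\|+Ce^{-c_0n}\|w\| .
\end{equation}

The form $\chi_1w$ can be regarded as a form on $\mathbb T$. By the spectral gap in Lemma \ref{trapped},
\[
\|\chi_1w\|\le C\big(\|P(\chi_1w)\|+|\la w,v_1\ra|\big).
\]

To estimate $w_2=(1-\chi_1)w$ we may change $H$ inside $D_{1/5}$ so that $|H-h_0|+\la x\ra|\partial H|=o(1)$ everywhere. Decompose $w_2=w'+d\phi$ on $B_{8R}$. The tensor $T=w'\otimes w'-\frac12|w'|^2H$ has divergence $Pw'\times w'$. For $X=x^i\partial_i$ and the outer normal $\nu$ we have $T(X,\nu)\ge0$ on the boundary, because $w'$ is normal there. Also $\la T,\nabla X\ra=-(\frac12+o(1))|w'|^2$. Integrating $\dv(T(X,\cdot))$ gives $\|w'\|\le CR\|Pw'\|$, and so $\|w_2\|\le CR\|Pw_2\|$.

The commutator $[P,\chi_1]$ is bounded and supported in $\overline S$, so \eqref{barrier} controls it. Since $Re^{-c_0n}\to0$, the lemma follows.
\end{proof}

By Lemma \ref{apriori} and duality, the equation $Pw+tv_1=f$ in $B_{8R}$ has a solution $(w,t)$ with $\|w\|+|t|\le CR\|f\|$ for every $f\in L^2$ of type $n$. No boundary condition is imposed. We write the equation in terms of $d-\omega_0*$ and take the solution of least Euclidean norm. It is linear in $f$ and continuous in the metric. The contraction principle then solves
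\[
Pw+tv_1=-Pv_1-tw,\qquad\|w\|+|t|\le CR^{-19}.
\]
So $v=v_1+w$ satisfies \eqref{beltrami} in $B_{8R}$, with $\omega=\omega_0-t$. In particular $v$ is divergence free and $C^{2,\alpha}$. Interior estimates lose only powers of $n$, so
\begin{equation}\label{tail}
\|v-v_1\|_{C^1(D_{1/6})}+\|v\|_{C^2(B_{7R}\setminus D_{1/6})}\le R^{-15}.
\end{equation}

On $\{3R<|x|<7R\}$ let $\zeta$ be the triple of $h$-harmonic functions equal to $x$ on the boundary. After scaling by $R$ we have $\zeta-x=o(1)$ in $C^{3,\alpha}$, so $\zeta$ is a $G$-equivariant chart. Let $\chi_R$ be a fixed smooth function of $|\zeta|/R$ that passes from $1$ to $0$ strictly inside $\Omega=\{4R<|\zeta|<5R\}$. Extend it by $1$ inside and by $0$ outside. Define
\[
E=\nu_0\,\omega^{-1}\curl_\gamma(\chi_Rv),\qquad\sigma_E(y)=\frac{\e^2}m\,\chi_1e^{2k}\,\overline{|E|_h^2},
\]
where $\nu_0>0$ is chosen so that $\int\sigma_E\,dy=2\pi$. Then $\dv_\gamma E=0$, $E=\nu_0e^{-U}v$ in $B_{3R}$, and $\nu_0$ is comparable to $\mu^{1/2}$.

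We pass from the bounds in Lemma \ref{trapped} to H\"older norms at scale $s$. This costs a factor $(ns)^\alpha\le C\mu^{-1/400}\la y\ra^\alpha$. Together with \eqref{tail} we get
\begin{equation}\label{E}
\begin{gathered}
E=O_0(\mu^{0.495}\e s^{-2}),\qquad E(\partial_\varphi)=O_0(\mu^{0.98}\e s^{-2})\ \text{in }D_{1/2},\\
\|\sigma_E-a^2\|_{\mathcal Y}=o(1),\qquad\big\|2(\mathcal J\,\overline{E\otimes E})_{ij}-m\e^{-2}a^2(y)\,\delta_{ij}\big\|_{L^1(D_{1/2})}=o(\mu).
\end{gathered}
\end{equation}
The convergence in $\mathcal Y$ uses parts (1) and (2) of Lemma \ref{trapped}.

Finally we choose $\Pi$, supported in $\overline\Omega$, so that
\begin{equation}\label{Pi}
\dv_h\widehat\Pi-\tfrac12(\tr_h\Pi)\,dU=2\dv_h\widehat{E\otimes E}-2|E|_h^2\,dU .
\end{equation}
By \eqref{conserv} and \eqref{tail}, the right side is supported in $\Omega$ and is $O(R^{-30})$ in $C^1$. In the coordinates $\zeta/R$, the left side is the flat divergence of $\widehat\Pi$ plus a term of order zero whose coefficients are $o(1)$ in $C^1$. Lemma \ref{A4} and a Neumann series give a $G$-invariant solution in $H^2_0(\Omega)\subset C^{1/2}$, with $\Pi=O_0(R^{-28})$.

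\subsection{The fixed point}
Put
\[
\mathcal E=\Ric(h)-2\,dU\otimes dU+2\,E\otimes E-\Pi,\qquad\mathcal B_h(T,Y)=\int\la\widehat T,\nabla Y\ra_h\,dv_h,\qquad Y_1=\chi_1\partial_\rho .
\]
Let $\mathcal Z$ be the space of tensors $dz\otimes Z+Z\otimes dz+\mathcal L_Vh_0$. Here $Z=Z_id\xi^i$ is axisymmetric, $V$ is an axisymmetric multiple of $\partial_\varphi$, and $Z,\partial V\in L^2$.

\begin{proposition}\label{fixed}
For large $n$ there are a point of $\mathcal M$ with $q=1+o(1)$, a constant $c$, and an oscillatory vector field $X=O_1(s^{-7/4})$ such that
\begin{gather}
\tilde{\mathcal E}=\tfrac12\mathcal L_X\bar h,\qquad\mathcal J\bar{\mathcal E}\in\mathcal Z,\qquad\mathcal B_{h_0}(\mathcal J\bar{\mathcal E},Y_1)=0,\label{red1}\\
\Delta_hU=|E|_h^2-\tfrac14\tr_h\Pi-c\,m\e^{-2}e^{-2k}\,\Xi(y).\label{red2}
\end{gather}
\end{proposition}

\begin{proof}
Following DeTurck \cite{De}, put $X=\dv_{\bar h}\tilde h-\frac12d\tr_{\bar h}\tilde h$ and write
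\[
\Ric(h)=\Ric(\bar h)-\tfrac12\bar h^{ij}\partial_i\partial_j\tilde h+\tfrac12\mathcal L_X\bar h+\mathcal N,\qquad
\Delta_hU=\Delta_{\bar h}\bar U+\bar h^{ij}\partial_i\partial_j\tilde U+\mathcal N' ,
\]
with Cartesian indices. Each term of $\mathcal N$ and $\mathcal N'$ has two derivatives in total and at least two small factors, one of which is oscillatory. By \eqref{M} and \eqref{b1},
\begin{equation}\label{N}
\mathcal N,\ \mathcal N',\ dU\otimes dU-d\bar U\otimes d\bar U=O_0(\mu^{1.96}\e^{3/4}s^{-11/4}).
\end{equation}
Define
\[
S=2\,dU\otimes dU-2\,E\otimes E+\Pi-\mathcal N,\qquad S'=|E|_h^2-\tfrac14\tr_h\Pi-\mathcal N',\qquad F=\mathcal J\bar S-\mathcal Q .
\]
With the operator $\mathcal G$ of Lemma \ref{A2}, and using Lemmas \ref{A1} and \ref{A3}, define a new point by
\begin{equation}\label{map}
\begin{aligned}
&\bar h^{ij}\partial_i\partial_j(\tilde h_+,\tilde U_+)=(-2\tilde S,\tilde S'),\qquad u_+=\mathcal GF,\\
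&\Delta_{h_0}U'_+=(\Delta_{h_0}-e^{2k}\Delta_{\bar h})\bar U+e^{2k}\bar S'-m\e^{-2}\sigma_E,\\
&\sigma_+=\sigma-\mathcal A^{-1}\Big(\chi\sigma-\sigma_E+\Xi\!\int\Xi\sigma+\sigma_0\,\theta\Big)\big|_{\chi=1,\ \theta=0},\qquad
q_+=q+\frac{\mathcal B_{h_0}(F,Y_1)}{4\pi^2m}.
\end{aligned}
\end{equation}
Thus $\sigma_+=\sigma-\mathcal A^{-1}(\sigma-\sigma_E+\Xi\int\Xi\sigma)$. We check that the new point lies in $\mathcal M$.

\emph{The fields.} By \eqref{E} and \eqref{N}, $\tilde S,\tilde S'=O_0(\mu^{0.99}\e^{3/4}s^{-11/4})$. Hence $\|(\tilde h_+,\tilde U_+)\|_{2,(\e/s)^{3/4}}\le C\mu^{0.99}$.

In $D_{1/4}$ we have $(\Delta_{h_0}-e^{2k}\Delta_{\bar h})\bar U=-\nabla b\cdot\nabla\bar U=O_0(\mu^{2.78}s^{-2})$. Outside $D_{1/4}$ this term is $O_0(\mu^{1.96}s^{-11/4})$. Since $\int_{D_{1/2}}s^{-2}d\xi\le C/\mu$, we get $\|U'_+\|_{**}\le C\mu^{1.78}$.

By \eqref{b4}, \eqref{Q}, \eqref{E} and \eqref{N},
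\begin{gather}
\|F\|_*\le C\mu^{0.99},\qquad\|F^{\rm odd}\|_*\le C\mu^{1.475},\qquad\|F_{33}\|_*\le C\mu^{1.9},\label{F1}\\
F_{ij}=2m^2\,\frac{\xi_i\xi_j}{s^4}-m\e^{-2}a^2(y)\,\delta_{ij}+F'_{ij},\qquad\|F'\|_{L^1(D_{1/2})}=o(\mu),\quad s^2F'=o(1).\label{F2}
\end{gather}
So the bounds on $u_+$, $u_+^{\rm odd}$ and $b_+$ in \eqref{M} follow from Lemma \ref{A2}.

That lemma also gives $k_+=-\chi N(\chi F_{11})+o(1)$. For $f$ supported in $D_{1/2}$ we have
\[
|Nf|\le\frac1{2\pi\mu}\|f\|_{L^1}+C\sup s^2|f|\qquad\text{on }D_{1/2}.
\]
Hence $|k_+|\le q^2+q+o(1)<3$, and $F'$ contributes $o(1)$ to $k_+$. Integrating the two explicit terms of \eqref{F2} against $\ln r$ gives
\[
k_+|_{\mathcal C}=\tfrac12q^2-q+o(1)=-\tfrac12+\tfrac12(q-1)^2+o(1),
\]
which is within $\delta^2$ of $-\frac12$.

\emph{The balance.} In $D_{1/5}$ the only nonzero component of $\nabla Y_1$ is $(\nabla Y_1)_{33}=1/\rho$. So \eqref{F1} and \eqref{F2} give
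\[
\mathcal B_{h_0}(F,Y_1)=\pi\int_{D_{1/5}}(F_{33}-F_{11}-F_{22})\,d\xi+o(\mu)=4\pi^2m(1-q)+o(\mu).
\]
Therefore $q_+=1+o(1)$.

\emph{The profile.} Since $|\beta-1|\le C\delta^2$ and $\int\Xi\sigma_0=0$,
\[
\mathcal A(\sigma_+-\sigma_0)=\sigma_E-\sigma_0-\mathcal K(\sigma-\sigma_0)=O(\delta^2)+o(1)\quad\text{in }\mathcal Y_0 .
\]
So $\|\sigma_+-\sigma_0\|_{\mathcal Y}\le\delta$ if $\delta$ is small. The same identity shows that $\sigma_+-\sigma_E$ and its gradient are $O(e^{-|y|})$. By \eqref{E}, the H\"older norm of $\sigma_+$ in \eqref{M} is at most $C\mu^{-0.01}$.

For fixed $n$ the map \eqref{map} is continuous on $\mathcal M$. Indeed, $\omega_0$ is simple, the sign of $v_0$ plays no role, and $(w,t)$ and $\Pi$ come from contractions that depend continuously on the data. The sources therefore converge locally uniformly, with uniform bounds, and the linear problems in \eqref{map} have unique solutions. The Schauder--Tychonoff theorem gives a fixed point.

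At the fixed point $\tilde{\mathcal E}=\frac12\mathcal L_X\bar h$ and $\mathcal J\bar{\mathcal E}=\Ric'(u)-F\in\mathcal Z$. The linearized Bianchi identity gives $\mathcal B_{h_0}(\Ric'(u),Y_1)=0$, and $q_+=q$ gives $\mathcal B_{h_0}(F,Y_1)=0$. This proves \eqref{red1}. Finally $\sigma=\sigma_E-c\,\Xi$ with $c=\int\Xi\sigma$. In particular $\chi\sigma=\sigma$, and \eqref{red2} follows from \eqref{ansatz} and \eqref{map}.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

Take the fixed point from Proposition \ref{fixed}. We use the Bianchi identity to remove the multiplier and the gauge terms together. Norms in this section are those of $L^2(\R^3)$.

\begin{proposition}\label{bianchi}
We have $c=0$ and $\mathcal E=0$.
\end{proposition}

\begin{proof}
The contracted Bianchi identity holds weakly for $C^2$ metrics. With \eqref{Pi} and \eqref{red2} it gives, for $Y\in\dot H^1(\R^3)$,
\begin{equation}\label{weak}
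\mathcal B_h(\mathcal E,Y)=-2c\,m\e^{-2}\int e^{-2k}\,\Xi\;Y(U)\,dv_h .
\end{equation}
Integration in $r$ shows that the quadratic mean of $Y$ over $\partial D_r$ is at most $C|\ln r|^{1/2}\|\partial Y\|$ for $r\le1/2$. With Hardy's inequality at infinity, this gives $\|Y/s\|\le C\mu^{-1}\|\partial Y\|$. Put $\mathsf f=|c|\mu^2/\e$. Since $|\partial U|\le C\mu^{0.98}/\e$, \eqref{weak} gives
\begin{equation}\label{upper}
|\mathcal B_h(\mathcal E,Y)|\le C\mu^{-0.52}\,\mathsf f\,\|\partial Y\| .
\end{equation}

Let $T=\mathcal J\bar{\mathcal E}$. For axisymmetric $Y=Y^i\partial_i+Y^\varphi\partial_\varphi$ put $Y^\sharp=Y-\chi A(Y)\partial_\varphi$. By \eqref{b1}, $\|\partial Y^\sharp\|\le C\|\partial Y\|$. Since $T_{33}=0$, the integrand of $\mathcal B_{\bar h}(\bar{\mathcal E},Y^\sharp)$ in $D_{1/4}$, with respect to $d\xi\,d\varphi$, is
\[
W\Big[\big(T_{ij}-\tfrac12T_{ll}\delta_{ij}\big)\partial_iY^j-\tfrac12T_{ll}\,Y^i\partial_i\ln W\Big]+\rho^2T_{3i}\big(\partial_iY^\varphi+\tau\epsilon_{ji}Y^j\big).
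\]
This expression does not contain $k$, and it is the integrand of $\mathcal B_{h_0}(T,Y)$ when $b=\tau=0$. Outside $D_{1/4}$ the metric is $\mu^{0.98}$-close to $h_0$. By symmetry $\mathcal B_{\bar h}(\tilde{\mathcal E},Y^\sharp)=0$. Using \eqref{b2} to replace $\bar h$ by $h$, we obtain
\begin{equation}\label{compare}
\big|\mathcal B_h(\mathcal E,Y^\sharp)-\mathcal B_{h_0}(T,Y)\big|\le C\|\mathcal E\|\big(\mu^{0.8}\|\partial Y\|+\mu^{1.45}\|Y/s\|\big).
\end{equation}

For $T=dz\otimes Z+Z\otimes dz+\mathcal L_Vh_0$ the flat divergence of $\widehat T$ is
\[
(\dv Z)\,dz+\iota_{\partial_z}dZ+\Delta V .
\]
The first two terms contain $\dv Z$ and all nonzero components of $dZ$. The last term has the opposite parity under $\varphi\mapsto-\varphi$. Hence $\|T\|$ is at most $C$ times the $\dot H^{-1}$ norm of this divergence. By \eqref{upper} and \eqref{compare},
\[
\|T\|\le C\mu^{0.45}\|\mathcal E\|+C\mu^{-0.52}\,\mathsf f .
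\]

Since $X$ is oscillatory, Poincar\'e's inequality in $\varphi$ gives $\|X/s\|\le C\mu^{1/2}\|\partial X\|$. Therefore
\[
\mathcal B_{\bar h}(\mathcal E,X)=\tfrac12\int\big(|\nabla X|^2-\Ric_{\bar h}(X,X)\big)dv_{\bar h}\ge c_0\|\partial X\|^2 .
\]
By \eqref{b2} and \eqref{upper}, $\|\partial X\|\le C\mu^{1.48}\|\mathcal E\|+C\mu^{-0.52}\,\mathsf f$. As $\|\mathcal E\|\le C(\|T\|+\|\partial X\|)<\infty$, we conclude that
\begin{equation}\label{Ebound}
\|\mathcal E\|\le C\mu^{-0.52}\,\mathsf f .
\end{equation}

Now take $Y=Y_1$. By \eqref{weak}, \eqref{b2} and \eqref{b3},
\[
\mathcal B_h(\mathcal E,Y_1^\sharp)=-4\pi c\,m^2\e^{-1}\Big(\int\Xi\,\partial_1N\sigma+o(1)\Big).
\]
By \eqref{Xi}, the modulus of this is at least $c_0\mathsf f$ if $\delta$ is small. On the other hand $\mathcal B_{h_0}(T,Y_1)=0$ and $\|Y_1/s\|\le C\mu^{-1/2}$. So \eqref{compare} and \eqref{Ebound} give
\[
\mathsf f\le C\mu^{0.8}\|\mathcal E\|\le C\mu^{0.28}\,\mathsf f .
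\]
Hence $\mathsf f=0$, and then $\mathcal E=0$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm3}.}
By Proposition \ref{bianchi}, $(h,U,E,\Pi)$ solves \eqref{model}. In harmonic charts of $h$ the Ricci equation is elliptic \cite{DK}. Near $\overline\Omega$ we use the harmonic chart $\zeta$, in which $\chi_R$ is smooth. Since $h,U\in C^{2,\alpha}$ and $\Pi\in H^2$, we have $h,U\in H^3_{\rm loc}$. If $h,U\in H^j_{\rm loc}$ with $j\ge3$, then $v,E\in H^j_{\rm loc}$ by \eqref{beltrami}. Next $\Pi\in H^j_0(\Omega)$, by iterating \eqref{Pi} with Lemma \ref{A4}. So $h,U\in H^{j+1}_{\rm loc}$. Hence the solution is smooth.

Statement (1) follows from \eqref{M} and Lemma \ref{basic}. Statement (2) follows from \eqref{b3}, Lemma \ref{trapped} and $q\to1$. In $D_{1/4}$ we have $dv_h=(1+o(1))e^{2k}\rho\,d\xi\,d\varphi$. So (3) follows from $\int\sigma_E=2\pi$, \eqref{decay} and \eqref{tail}. \qed

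\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\noindent\textbf{Proof of Theorem \ref{thm1}.}
Take the solution of Theorem \ref{thm3} and put $\gamma=e^{-2U}h$. As shown in Section 2, $(\gamma,E)$ solves \eqref{constraints} on $\R^3$, and the static metric and the standing wave solve \eqref{EM} on $\R\times B_{3R}$. Outside $D_{1/2}$ the coordinate speed of light is $1+o(1)$. So $\{|t|\le R,\ |x|\le R\}$ lies in the domain of dependence of $\{0\}\times B_{3R}$. By uniqueness \cite{CG}, it embeds in the maximal development of the data. Statement (1) follows from Theorem \ref{thm3}.

Outside $B_{6R}$ the pair $(\gamma,e^U)$ is static vacuum and decays like $|x|^{-3/4}$. Such an end is asymptotically Schwarzschild in suitable coordinates, and its ADM mass equals its Komar mass \cite{Be,KM}. Hence
\[
M=\frac1{4\pi}\int\Delta_hU\,dv_h=\frac1{4\pi}\int|E|_h^2\,dv_h+O(R^{-25})=(\pi+o(1))\mu .
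\]
This is (2). Since $e^U|E|_\gamma^2\,dv_\gamma=|E|_h^2\,dv_h$, (3) follows from Theorem \ref{thm3}(3).

Suppose that $\gamma$ has a closed embedded minimal surface. We have $\Scal(\gamma)\ge0$. By Huisken and Ilmanen \cite{HI} there is then an outermost minimal surface, and each of its components $\Sigma$ has area at most $16\pi M^2=o(1)$. Fix a small $r_0>0$. Outside $D_{r_0/2}$ the metric $\gamma$ tends to $h_0$ in $C^2$. By the monotonicity formula, a closed minimal surface through a point outside $D_{r_0}$ has area at least $c_0r_0^2$. So $\Sigma\subset D_{r_0}$ for large $n$. There
\[
\nabla^2_\gamma(r^2)=2|d\xi|^2+O(r_0+\mu^{0.98}).
\]
The trace of $|d\xi|^2$ over any two-plane is at least $c_0$. So $\Delta_\Sigma r^2>0$ if $r_0$ is small, which is impossible on a closed surface. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm2}.}
Let $n$ be the least integer with $R\ge T$. Then $|\ln\e|=(1+o(1))\ln\ln T$. The data $(M^{-2}\gamma,E)$ satisfy \eqref{constraints} and have mass $1$. In the rescaled coordinates $x/M$ the circle $\mathcal C$ has radius $1/M=(\frac1\pi+o(1))\ln\ln T$. By Theorem \ref{thm1}(3), the tube of width $\e|\ln\e|/M=o(1)$ carries all but a fraction $O(\e)$ of the energy. The metric and the energy density in that tube are static for a proper time at least $c_0R/M\ge T$. \qed

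\section{Appendix: Linear estimates}

We use two standard facts about the axis, for regularity $C^\alpha$ and $C^{2,\alpha}$. An axisymmetric function has this regularity, in any dimension, exactly when it has it as an even function of $\rho$. If $T$ is an axisymmetric tensor with this regularity, then so are the functions $T_{11}$, $T_{22}$, $T_{33}$, and $T_{11}=T_{33}$ on the axis. The second fact is seen by restricting $T$ to a plane through the axis. Put $\Delta_j=\Delta_\xi+(j-2)\rho^{-1}\partial_\rho$. For $j\ge3$ this is the Laplacian of $\R^j$ on axisymmetric functions.

\begin{alemma}\label{A1}
Let $F$ be an axisymmetric function with $\|F\|_*\le1$. Then $\nabla N(\chi F)=O_1(s^{-1})$ in $D_{1/2}$. Let $j=3$ or $4$, or let $j=1$ and $F=0$ on the axis. Then $\Delta_jf=F$ has a solution $f=\Delta_j^{-1}F$ with $\|f\|_{**}\le C$, and $f'=f-\chi N(\chi F)$ satisfies
\[
|f'|+s^{1/2}|\nabla f'|\le C .
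\]
For $j=1$ we also have $\|f\,d\rho^2\|_{**}\le C$. The bound $\|\Delta_{h_0}^{-1}F\|_{**}\le C\|F\|_*$ holds for axisymmetric tensors as well.
\end{alemma}

\begin{proof}
If $r\le\e$, then $|\nabla N(\chi F)|\le C\int s^{-2}|\xi-\xi'|^{-1}d\xi'\le C/\e$. If $r>\e$, the region $|\xi'|>r/2$ contributes at most $C/r$. In the region $|\xi'|<r/2$ we freeze the kernel at $\xi'=0$. The frozen part is at most $Cr^{-1}|\int_{D_{r/2}}\chi F|$, and the error is at most $Cr^{-2}\int_{D_{r/2}}|\xi'|s^{-2}d\xi'$. Both are $O(1/r)$. The same splitting bounds $N(\chi F)$ on $\partial D_{1/2}$, and Schauder estimates give the first claim.

It follows that $F'=F-\Delta_j(\chi N(\chi F))=O_0(s^{-1}\la x\ra^{-7/4})$. For $j=3,4$ let $f'$ be the Newtonian potential of $F'$ in $\R^j$. Near $\mathcal C$ the gradient of the kernel, integrated over the angles, is $O(|\xi-\xi'|^{-1})$. This gives $|f'|\le C\la x\ra^{-3/4}$ and $|\nabla f'|\le Cs^{-1/2}\la x\ra^{-5/4}$. Schauder estimates give the H\"older bounds. For tensors we subtract $\chi N(\chi F)$ from each frame component and argue in the same way.

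For $j=1$ we use $\Delta_1(\rho^2\lambda)=\rho^2\Delta_5\lambda$. Let $\lambda$ be the Newtonian potential of $F'/\rho^2$ in $\R^5$, and put $f'=\rho^2\lambda$. Near $\mathcal C$ nothing changes. Away from $\mathcal C$ we have $|F'|/\rho^2\le C(\rho/\la x\ra)^{\alpha-2}\la x\ra^{-19/4}$. Hence $\lambda=O_0(\la x\ra^{-11/4})$ there, by the Morrey estimate for potentials. Apply Schauder estimates to $\lambda-\lambda(x)$ on balls of radius $\rho/2$. They show that $\rho\,\partial\lambda$ and $\rho^2\partial^2\lambda$ obey the same $C^\alpha$ bound and vanish on the axis. So $\lambda x_ix_l=O_2(\la x\ra^{-3/4})$ for $i,l\in\{1,2\}$, as required.
\end{proof}

\begin{alemma}\label{A2}
There is a linear map $\mathcal G$ from $G$-invariant axisymmetric symmetric tensors to tensors $u=\mathcal GF$ of the form \eqref{u}, such that $\Ric'(u)-F\in\mathcal Z$ and
\begin{gather*}
\|u\|_{**}\le C\|F\|_*,\qquad\|u^{\rm odd}\|_{**}\le C\|F^{\rm odd}\|_*,\qquad\|b\|_{**}\le C\|F_{33}\|_*,\\
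|k+\chi N(\chi F_{11})|\le C\big(\|F\|_*+\mu^{-1}\|F_{33}\|_*\big).
\end{gather*}
\end{alemma}

\begin{proof}
Put $u^{\rm odd}=-2\Delta_{h_0}^{-1}F^{\rm odd}$. Then $\Ric'(u^{\rm odd})=F^{\rm odd}+\mathcal L_Vh_0$, where $V=\frac12\dv u^{\rm odd}$ is azimuthal. For the even part write $k=b+\vartheta$. Linearizing \eqref{KK} gives
\[
\Ric'_{33}=-\Delta_4b,\qquad\Ric'_{11}-\Ric'_{33}=-\Delta_1\vartheta-b_{\rho\rho}+\rho^{-1}b_\rho .
\]
Define
\[
b=-\Delta_4^{-1}F_{33},\qquad\vartheta=\Delta_1^{-1}\big(F_{33}-F_{11}-b_{\rho\rho}+\rho^{-1}b_\rho\big).
\]
The last source vanishes on the axis. By the divergence theorem on $D_a$, we have $\|b_{\rho\rho}-\rho^{-1}b_\rho\|_*\le C\|b\|_{**}$. The even part of $u$ is $2b\,h_0+2\vartheta|d\xi|^2$, so the estimates follow from Lemma \ref{A1}. The even part of $\Ric'(u)-F$ has only the components $12$ and $22$. It therefore has the form $dz\otimes Z+Z\otimes dz$.
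\end{proof}

\begin{alemma}\label{A3}
Every oscillatory tensor $T$ satisfies, on each circle about the axis,
\begin{equation}\label{poincare}
\sup|T|\le C\mu^{1/2}s\,\sup|\partial T| .
\end{equation}
For oscillatory $F$, the equation $\bar h^{ij}\partial_i\partial_jT=F$ has a unique oscillatory solution with $\|T\|_{2,s^{-3/4}}\le C\|F\|_{0,s^{-11/4}}$.
\end{alemma}

\begin{proof}
The frame components of $T$ have period $\pi/n$ and mean zero. Hence $\sup|T|\le Cn^{-1}(\rho\sup|\partial T|+\sup|T|)$. Since $\rho/n\le Cs/(n\e)\le C\mu^{1/2}s$, this gives \eqref{poincare}. It applies to $\partial T$ as well.

The Schauder estimate bounds $\|T\|_{2,s^{-3/4}}$ by $C\|F\|_{0,s^{-11/4}}+C\sup s^{3/4}|T|$. The last term is absorbed by \eqref{poincare}. The same estimate holds along the segment of operators joining $\bar h^{ij}\partial_i\partial_j$ to $\Delta_{h_0}$, and all of them commute with rotations about the axis. The Laplacian of $\R^3$ is invertible between these weighted spaces, so the continuity method applies.
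\end{proof}

\begin{alemma}\label{A4}
On the shell $\{4<|\zeta|<5\}$ there is a linear map from $G$-invariant vector fields $f$ to $G$-invariant symmetric tensors $T$ with $\partial_jT^{ij}=f^i$. It is bounded from $H^p_0$ to $H^{p+1}_0$ for every integer $p\ge0$.
\end{alemma}

\begin{proof}
Bogovskii's operator is a right inverse of the divergence on functions of mean zero, with these mapping properties \cite{BS}. No nonzero Euclidean Killing field is $G$-invariant, so $f$ is orthogonal to all Killing fields. We can therefore solve $\partial_jS^{ij}=f^i$, and the antisymmetric part $S^{[ij]}$ has mean zero. Solve $\partial_lQ^{ijl}=S^{[ij]}$ with $Q$ antisymmetric in $i,j$. Belinfante's tensor
\[
T^{ij}=S^{(ij)}+\partial_l(Q^{ilj}+Q^{jli})
\]
is symmetric and has divergence $f$. Finally we average over $G$.
\end{proof}

\end{document}
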